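\documentclass[a4paper,12pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=\textup{(\alph*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\DPP}{DPP}
\newcommand\E{\mathrm E}
\newcommand\Prob{\mathrm P}
\newcommand\R{\mathbb R}
\newcommand\bX{\bm X}
\newcommand\bx{\bm x}
\newcommand\dd{\,\mathrm d}

\begin{document}
\title{Likelihood asymptotics for determinantal point processes in
Euclidean space and on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study maximum likelihood estimation for a parametric determinantal
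point process which is observed once, in a growing window of $\R^d$ or on
a growing sphere. We prove that the estimator is consistent,
asymptotically normal and efficient, and that the likelihood ratio
statistic is asymptotically $\chi^2$. This answers a question left open
since these models were introduced to spatial statistics. The result
holds in every dimension and at every intensity below the existence
bound, without a mixing assumption. It covers the Gaussian,
Whittle--Mat\'ern, Cauchy and power exponential spectral models. The
proof expresses the score through a random projection in the spectral
domain. We also prove that the approximate likelihood of Poinas and
Lavancier gives a consistent estimator.
\end{abstract}

\section{Introduction}

A determinantal point process (DPP) describes a pattern of mutually
repelling points, and unlike most Gibbs processes it has a likelihood
with a known normalizing constant. For this reason Lavancier, M{\o}ller
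and Rubak \cite{LMR} proposed to fit stationary DPPs on $\R^d$ by maximum
likelihood. The asymptotic theory has remained open, cf.\ \cite{BL,PL}:
given one pattern in a large window, is the maximum likelihood estimator
(MLE) consistent, and is it asymptotically normal?

Such results are known for minimum contrast estimators \cite{BL} and for
estimating equations \cite{PDL,LPW}, which are built from low order
moments. For the MLE they are known when many independent copies of a DPP
on a fixed finite set are observed \cite{BMRU}. For Gibbs processes,
consistency is proved in \cite{DL} and asymptotic normality for weak
interactions in \cite{Jensen}. The work closest to ours is that of Poinas
and Lavancier \cite{PL}, who derive and partly justify a large window
approximation of the DPP likelihood. We know of no earlier proof of
consistency or asymptotic normality of the MLE for the models of
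\cite{LMR}. The difficulty is that the score involves the inverse of a
large and possibly very ill-conditioned random matrix, so it is not a sum
of local terms.

Our starting point is the treatment of the sphere by M{\o}ller, Nielsen,
Porcu and Rubak \cite{MNPR}. They use that isotropy fixes the
eigenfunctions of the kernel, so that a model is specified by its
eigenvalues alone. For the parameter which scales the kernel in the
density, they find that the score is the centred number of points and
that the observed information is non-random \cite[Section~4.3]{MNPR}. We
show that every parameter of a spectral model behaves in nearly this way.

Section~\ref{s:prelim} sets up spectral models on $\R^d$ and on the
sphere in a common notation.

Section~\ref{s:score} associates with a point pattern an orthogonal
projection $P$ in the spectral domain. The number of points is $\tr P$,
and a general score is a centred version of $\tr(PA)$ for a non-random
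operator $A$. One determinant identity then gives both moment bounds and
a central limit theorem.

Section~\ref{s:main} contains the main result, Theorem~\ref{t:main}. It
also treats the approximation from \cite{PL} and verifies our conditions
for the standard models.

Section~\ref{s:final} lists what is not covered. The proofs are in
Appendices~\ref{a:score}--\ref{a:approx}.

\section{Preliminaries}\label{s:prelim}

Section~\ref{s:schemes} introduces the observation schemes,
Section~\ref{s:lik} recalls the likelihood and two general facts on DPPs,
and Section~\ref{s:cond} states our conditions.

\subsection{Spectral models}\label{s:schemes}

We observe the process in a bounded Borel set $W=W_n$ of volume $w=w_n$.
The index $n$ is usually suppressed, and $c$ denotes a positive constant
which is independent of $n$ and may change between occurrences. Each of
two schemes provides a measure $\mu$ and, for real $g\in L^1(\mu)$, a
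Hermitian kernel $C[g]$.

\begin{itemize}
\item[(E)] The state space is $\R^d$, $\mu$ is $(2\pi)^{-d}$ times
Lebesgue measure, and
\[
C[g](x,y)=\int g(\xi)e^{i\xi\cdot(x-y)}\dd\mu(\xi).
\]
\item[(S)] The state space is the $d$-dimensional sphere of radius
$r=r_n\ge1$, where $r_n\to\infty$. Functions $g$ are radial and are
regarded as functions of $|\xi|$. With $Y_{\ell,k}$, $k=1,\ldots,m_\ell$,
the spherical harmonics of degree $\ell$, orthonormal on this sphere,
\[
C[g](x,y)=\sum_{\ell=0}^\infty g(\ell/r)\sum_{k=1}^{m_\ell}
Y_{\ell,k}(x)\overline{Y_{\ell,k}(y)}.
\]
The measure $\mu$ has mass $m_\ell/(\sigma_dr^d)$ at $\ell/r$, where
$\sigma_d$ is the surface measure of the unit sphere.
\end{itemize}

Let $W_{\ominus s}$ be the set of points whose open ball of radius $s$ is
contained in $W$. We assume throughout that
\begin{equation}\label{e:window}
w\to\infty,\qquad |W_{\ominus s}|/w\to1\quad\text{for every }s>0.
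\end{equation}

Let $K[g]$ be the integral operator on $L^2(W)$ with kernel $C[g]$. In
both schemes $C[g]$ is continuous, $C[g](x,x)=\int g\dd\mu$, and
$|C[g]|\le\int|g|\dd\mu$; in (S) this is the addition formula. The trace
norm of $K[g]$ is at most $w\int|g|\dd\mu$, and $0\le K[g]\le\sup g$ if
$g\ge0$.

\begin{definition}\label{d:adm}
A function $\varphi$ is \emph{admissible} with constant $\delta\in(0,1)$
if $0<\varphi\le1-\delta$ and $\int\varphi\dd\mu\le1/\delta$. We then
write $\bX\sim\DPP(\varphi)$ if $\bX$ is the point process on $W$ whose
joint intensities are $\det(C[\varphi](x_i,x_j))_{i,j}$.
\end{definition}

Comments to Definition~\ref{d:adm}:
\begin{enumerate}
\item In (E), $\bX$ is the restriction to $W$ of the stationary DPP with
spectral density $\varphi$. The existence condition is $\varphi\le1$, cf.\
\cite{LMR}.
\item In (S), the values $\varphi(\ell/r)$ are the Mercer coefficients of
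\cite{MNPR}, and $W$ may be the whole sphere. After rescaling, (S) is the
high intensity limit on the unit sphere.
\end{enumerate}

\subsection{The likelihood}\label{s:lik}

For a function $F$ of finite configurations, write
$\int F\dd\bx=\sum_{k\ge0}(k!)^{-1}\int_{W^k}F$. Put $K=K[\varphi]$ and
$C=C[\varphi]$. By \cite{Macchi}, $\DPP(\varphi)$ has density
\begin{equation}\label{e:density}
f_\varphi(\{x_1,\ldots,x_k\})=\det(1-K)\det(L(x_i,x_j))_{i,j=1,\ldots,k},
\end{equation}
where
\[
L(x,y)=C(x,y)+\langle C(\cdot,x),(1-K)^{-1}C(\cdot,y)\rangle_{L^2(W)}
\]
is the kernel of $K(1-K)^{-1}$. Inner products are linear in the second
argument.

Since $\varphi>0$, the kernel $C$ is strictly positive definite, so
$f_\varphi(\bx)>0$ for every configuration of distinct points. By the
bounds in Section~\ref{s:schemes}, for fixed $\bx$ the map
$\varphi\mapsto\log f_\varphi(\bx)$ is continuously Fr\'echet
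differentiable on an $L^1(\mu)$-neighbourhood of each admissible
$\varphi$. If $a$ is real and $a\varphi\in L^1(\mu)$, let
$S(a)=S(a)(\bx)$ be its derivative in the direction $a\varphi$. We call
$S(a)$ the \emph{score}. For fixed $\bx$ it is linear and continuous in
$a\varphi\in L^1(\mu)$.

We use two facts on a DPP $\bX$ with a Hermitian kernel and
$\eta=\E\#\bX<\infty$. First, by Pemantle and Peres
\cite[Theorem~3.6]{PP}, if $F$ changes by at most 1 when a point is
added, then
\begin{equation}\label{e:PP}
\Prob\{|F(\bX)-\E F(\bX)|\ge y\}\le
5\exp\Bigl(-\frac{y^2}{16(y+2\eta)}\Bigr),\qquad y>0.
\end{equation}
Second, $\bX$ is negatively associated \cite{Ghosh,Lyons}: square
integrable increasing functions of its restrictions to two disjoint sets
have non-positive covariance.

\subsection{Regularity conditions}\label{s:cond}

Let $O\subset\R^p$ be open and let $\varphi_\theta:\R^d\to(0,1)$,
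$\theta\in O$, be given functions, radial in scheme (S). Put
\[
a_\theta=\nabla_\theta\log\varphi_\theta,\qquad
C_\theta(x)=(2\pi)^{-d}\int_{\R^d}\varphi_\theta(\xi)e^{i\xi\cdot x}\dd\xi .
\]
Our conditions are as follows.
\begin{itemize}
\item[(C1)] $a_\theta(\xi)$ exists, and $\varphi_\theta(\xi)$ and
$a_\theta(\xi)$ are continuous in $(\theta,\xi)$.
\item[(C2)] There is $q>\max(p,2)$ such that, on each compact subset of
$O$ and for some $\delta,\varepsilon,c>0$,
\[
\varphi_\theta(\xi)\le1-\delta,\qquad
\varphi_\theta(\xi)(1+|a_\theta(\xi)|)^q\le c(1+|\xi|)^{-d-\varepsilon}.
\]
\item[(C3)] The map $\theta\mapsto|C_\theta(\cdot)|^2$ is injective, and
$h\cdot\nabla_\theta|C_\theta(\cdot)|^2\equiv0$ implies $h=0$.
\end{itemize}
Condition (C3) says that the intensity and the pair correlation function
identify $\theta$, globally and to first order. Condition (C2) allows
$a_\theta$ to be unbounded, as it is for the Gaussian model.

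In both schemes $\mu\{|\xi|\le s\}\le c(1+s)^d$. Hence the bound in (C2)
is $\mu$-integrable, with tails which are small uniformly in $n$. It
follows that the $\varphi_\theta$ are admissible with a common constant on
compact sets, that $\theta\mapsto\varphi_\theta$ is $C^1$ into $L^1(\mu)$,
and that, uniformly in $n$,
\begin{equation}\label{e:dqm}
\bigl\|\sqrt{\varphi_{\theta+h}}-\sqrt{\varphi_\theta}
-\tfrac12(h\cdot a_\theta)\sqrt{\varphi_\theta}\bigr\|_{L^2(\mu)}=o(|h|)
\qquad\text{as }h\to0.
\end{equation}
We write $f_\theta$, $\Prob_\theta$, $\E_\theta$ for the density, law and
expectation of $\DPP(\varphi_\theta)$, and
$S_\theta=\nabla_\theta\log f_\theta$. By the chain rule,
$h\cdot S_\theta=S(h\cdot a_\theta)$.

\section{Spectral representation of the score}\label{s:score}

Section~\ref{s:proj} defines the random projection, and
Section~\ref{s:results} states its consequences.

\subsection{The projection associated with a pattern}\label{s:proj}

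Fix an admissible $\varphi$. In (E), let $H=L^2(\mu)$ and
$\psi_x(\xi)=\sqrt{\varphi(\xi)}e^{-i\xi\cdot x}$. In (S), let $H$ be the
square summable sequences indexed by $(\ell,k)$, and
$\psi_x(\ell,k)=\sqrt{\varphi(\ell/r)}\,\overline{Y_{\ell,k}(x)}$. A
bounded real function $a$ acts on $H$ by multiplication, and
$\langle\psi_x,a\psi_y\rangle=C[a\varphi](x,y)$. Define
\[
G=\int_W\psi_x\psi_x^*\dd x,\qquad R=(1-G)^{-1},\qquad z_x=R^{1/2}\psi_x .
\]
The operators $G$ and $K$ have the same non-zero eigenvalues, so
$0\le G\le1-\delta$ and $\tr G\le w/\delta$. Expanding $R$ in powers of
$G$ gives
\begin{equation}\label{e:gram}
L(x,y)=\langle\psi_x,R\psi_y\rangle=\langle z_x,z_y\rangle .
\end{equation}
Let $P$ be the orthogonal projection of $H$ onto the span of
$\{z_x:x\in\bX\}$. Its rank is $N=\#\bX$.

\subsection{Results}\label{s:results}

\begin{theorem}\label{t:score}
Let $\varphi$ be admissible with constant $\delta$, and
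$\bX\sim\DPP(\varphi)$.
\begin{enumerate}
\item For every bounded self-adjoint operator $B$ on $H$,
\begin{equation}\label{e:key}
\E\det(1+PBP)=\det(1+GB).
\end{equation}
\item If $a$ is bounded, then
\[
S(a)=\tr\{(P-G)A\},\qquad A=R^{1/2}aR^{1/2}.
\]
\item If $\int a^2\varphi\dd\mu<\infty$, then $\E S(a)=0$ and
\[
\E S(a)^2\le\delta^{-2}w\int a^2\varphi\dd\mu .
\]
If $\int(1+|a|)^q\varphi\dd\mu\le M$, $2\le m<q$ and $w\ge1$, then
$\E|S(a)|^m\le c\,w^{m/2}$, where $c$ depends only on $\delta,m,q,M$.
\item If $\varphi'$ is also admissible with constant $\delta$, then
\[
\int|f_\varphi-f_{\varphi'}|\dd\bx\le
2\delta^{-1}\sqrt w\,\|\sqrt\varphi-\sqrt{\varphi'}\|_{L^2(\mu)} .
\]
\item Let $\varphi$ and $a$ depend on $n$, with $\delta$ fixed and $a$
uniformly bounded. Put $t=w^{-1/2}$ and $\tau^2=t^2\Var S(a)$. Then
\[
\log\frac{f_{\varphi(1+ta)}(\bX)}{f_\varphi(\bX)}
=tS(a)-\frac{\tau^2}2+o_{\Prob}(1).
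\]
Along any subsequence on which $\tau\to\tau_\infty$, $tS(a)$ converges in
law to $\mathcal N(0,\tau_\infty^2)$.
\end{enumerate}
\end{theorem}

Comments to Theorem~\ref{t:score}, which is proved in
Appendix~\ref{a:score}:
\begin{enumerate}
\item If $W$ is the whole sphere, then $G$ is multiplication by
$\varphi$. For diagonal $B$, the right side of \eqref{e:key} is then the
generating function of the Bernoulli variables in
\cite[Theorem~3.2(b)]{MNPR}. The identity is a form of the Cauchy--Binet
formula. Its linear term, $\E P=G$, is known for finite DPPs, see
\cite{DKM} and the related mean projection theorem \cite{KL}.
\item On the whole sphere, $a=1-\varphi$ gives $A=1$ and $S(a)=N-\E N$.
This is the score in \cite[Section~4.3]{MNPR}. For bounded $a$, adding a
point changes $S(a)$ by at most $\|A\|$, however badly the matrix in
\eqref{e:density} is conditioned.
\item These moment bounds are of the same order as for independent
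observations.
\item This allows us to replace an unbounded $a$ by a bounded one.
\item No spatial decorrelation is used. The quadratic term of the log
likelihood ratio concentrates, and a likelihood ratio has mean one. That
these two facts force the linear term to be Gaussian is a principle from
Le Cam's theory \cite{LCY}.
\end{enumerate}

\section{Maximum likelihood estimation}\label{s:main}

In this section (C1)--(C3) hold, $\Theta\subset O$ is compact, and the
true parameter $\theta_0$ is an interior point of $\Theta$. Probabilities
refer to $\theta_0$ unless another parameter is indicated.

\subsection{The exact likelihood}

Let $\hat\theta$ be a measurable maximizer of $f_\theta(\bX)$ over
$\Theta$, and let $\mathcal I=\E S_{\theta_0}S_{\theta_0}^\top$ be the
Fisher information. Put
\[
J=\mathcal I/w,\qquad \Delta=S_{\theta_0}/\sqrt w,\qquad
Z(h)=f_{\theta_0+h/\sqrt w}(\bX)/f_{\theta_0}(\bX).
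\]

\begin{theorem}\label{t:main}
In both schemes \textup{(E)} and \textup{(S)} we have:
\begin{enumerate}
\item For large $n$, the eigenvalues of $J$ lie in $[1/c,c]$.
\item For large $n$ and all $s>0$,
\[
\Prob(\sqrt w\,|\hat\theta-\theta_0|>s)\le c\,e^{-s^2/c}.
\]
\item $J^{-1/2}\Delta$ converges in law to $\mathcal N(0,1_p)$, and for
every $s>0$,
\[
\sup_{|h|\le s}\bigl|\log Z(h)-h\cdot\Delta+\tfrac12h^\top Jh\bigr|\to0
\quad\text{in probability}.
\]
\item $\sqrt w(\hat\theta-\theta_0)=J^{-1}\Delta+o_{\Prob}(1)$. In law,
\[
\mathcal I^{1/2}(\hat\theta-\theta_0)\to\mathcal N(0,1_p),\qquad
2\log\frac{f_{\hat\theta}(\bX)}{f_{\theta_0}(\bX)}\to\chi^2_p ,
\]
and all moments converge in the first limit.
\item In scheme \textup{(E)}, suppose $W=r_nW_0$, where $r_n\to\infty$ and
$W_0$ has positive volume and a boundary of volume zero. Then $J$ tends to
a positive definite matrix $J_\infty$ which does not depend on $W_0$, and
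$\sqrt w(\hat\theta-\theta_0)\to\mathcal N(0,J_\infty^{-1})$ in law.
\end{enumerate}
\end{theorem}

Comments to Theorem~\ref{t:main}, which is proved in
Appendices~\ref{a:test} and~\ref{a:main}:
\begin{enumerate}
\item Thus the information is of the order of the number of points.
\item In particular, the global maximizer is consistent. We follow the
method of Ibragimov and Has'minskii \cite{IH}, which requires moments of
$S_\theta$ only under $\Prob_\theta$.
\item This is local asymptotic normality. It gives the H\'ajek--Le Cam
lower bounds for arbitrary estimators along any subsequence on which $J$
converges, cf.\ \cite[Chapter~II]{IH}.
\item By the expansion and Le Cam's third lemma, the MLE is regular and
attains the bound in the convolution theorem. Hence no regular estimator,
moment based or otherwise, has a smaller asymptotic variance. The
$\chi^2$ limit gives confidence regions without knowledge of
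$\mathcal I$.
\item The shape of the window affects only lower order terms.
\end{enumerate}

\subsection{An approximate likelihood}

On the whole sphere, \eqref{e:density} is an explicit series in the
Mercer coefficients. In scheme (E) it requires a Fredholm determinant and
a resolvent on $W$. Up to a factor not depending on $\theta$, Poinas and
Lavancier \cite{PL} replace it by
\[
\tilde f_\theta(\bx)=\exp\Bigl(w\int\log(1-\varphi_\theta)\dd\mu\Bigr)
\det(C[\chi_\theta](x_i,x_j))_{i,j},\qquad
\chi_\theta=\frac{\varphi_\theta}{1-\varphi_\theta}.
\]
The following theorem is proved in Appendix~\ref{a:approx}.

\begin{theorem}\label{t:approx}
In scheme \textup{(E)}, let $\tilde\theta$ be a measurable maximizer of
$\tilde f_\theta(\bX)$ over $\Theta$. For every $\varepsilon>0$ there is
$c$ such that $\Prob(|\tilde\theta-\theta_0|\ge\varepsilon)\le e^{-w/c}$
for large $n$.
\end{theorem}

\subsection{Parametric models}\label{s:models}

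In each example, $O$ consists of the stated parameter values for which
$\sup\varphi_\theta<1$. Shape parameters may be estimated or held fixed.

We verify (C3) in two steps. If each $C_\theta$ is positive or real
analytic, then $C_\theta^2$ determines $C_\theta$, since $C_\theta(0)>0$,
and the zeros of $C_\theta$ are nowhere dense. So (C3) reduces to the same
condition with $C_\theta$, or equivalently $\varphi_\theta$, in place of
$|C_\theta|^2$. In the examples, the parameters can be read off from
$\log\varphi_\theta$ or $\log C_\theta$, and the partial derivatives of
that function are linearly independent.

\subsubsection{Models on Euclidean space}

Let $\rho,\alpha,\nu>0$, and normalize so that $C_\theta(0)=\rho$. Up to
parametrization, the models of \cite{LMR} are the following.
\begin{itemize}
\item \emph{Gaussian}: $C_\theta(x)=\rho\exp(-|x/\alpha|^2)$. Here
$\varphi_\theta$ is Gaussian and $a_\theta=O(1+|\xi|^2)$.
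\item \emph{Whittle--Mat\'ern}:
$\varphi_\theta\propto(1+|\alpha\xi|^2)^{-\nu-d/2}$. Here $C_\theta>0$ and
$a_\theta=O(\log(2+|\xi|))$.
\item \emph{Cauchy}: $C_\theta(x)=\rho(1+|x/\alpha|^2)^{-\nu-d/2}$. Here
\[
\varphi_\theta(\xi)\propto\int_0^\infty
s^{\nu-1}\exp\{-s-|\alpha\xi|^2/(4s)\}\dd s
\]
decays exponentially and $a_\theta=O(1+|\xi|)$.
\item \emph{Power exponential spectral}:
$\varphi_\theta\propto\exp(-|\alpha\xi|^\nu)$. Here $a_\theta$ grows at
most polynomially. The kernel is positive for $\nu\le2$, being a multiple
of a stable density, and real analytic for $\nu\ge1$.
\end{itemize}
Hence (C1)--(C3) hold in all four cases, for every $d$.

\subsubsection{Models on the sphere}

The four radial functions above also define models in scheme (S). For
$d=1$, the second gives the circular Mat\'ern model discussed in
\cite[Section~4.3.5]{MNPR}. The spectral model of
\cite[Section~4.3.4]{MNPR}, with range parameter $r\alpha$, corresponds to
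\[
\varphi_\theta(\xi)=\frac1{1+\beta\exp(|\xi/\alpha|^\kappa)},\qquad
\theta=(\alpha,\beta,\kappa).
\]
For $\alpha,\beta>0$ and $\kappa>1$, the kernel $C_\theta$ is real
analytic and $a_\theta$ grows at most polynomially. The partial
derivatives of $\log\{\varphi_\theta/(1-\varphi_\theta)\}$ span the
functions $1$, $|\xi|^\kappa$ and $|\xi|^\kappa\log|\xi|$. So
Theorem~\ref{t:main} applies to all three parameters.

\section{Concluding remarks}\label{s:final}

We have shown that the classical theory of maximum likelihood holds for
smooth identifiable spectral DPP models throughout the interior of their
existence region. The property of these models that we used most is that
the eigenfunctions do not depend on the parameter.

Several cases are not covered. We exclude the boundary $\sup\varphi=1$,
which contains the most repulsive DPPs of \cite{MNPR}, and spectral
densities with compact support. We do not treat intensities depending on
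covariates. In scheme (S) we have not shown that $J$ converges, although
parts (a)--(d) of Theorem~\ref{t:main} do not need this. Finally,
Theorem~\ref{t:approx} gives consistency only. We make no claim about the
limit law of $\tilde\theta$, which may be affected by edge effects.

\appendix

\section{Proof of Theorem~\ref{t:score}}\label{a:score}

We begin with a lemma which will be used again in
Appendix~\ref{a:approx}.

\begin{lemma}\label{l:proj}
Let $x\mapsto z_x$ be a bounded continuous map from $W$ to a Hilbert
space, such that the vectors at distinct points are linearly independent.
Put $\Lambda=\int_Wz_xz_x^*\dd x$ and $G=\Lambda(1+\Lambda)^{-1}$. Let
$\bX$ have density
$\det(\langle z_{x_i},z_{x_j}\rangle)_{i,j}/\det(1+\Lambda)$, and let $P$
project onto the span of $\{z_x:x\in\bX\}$. Let $B$ be bounded and
self-adjoint, and put $Y=\tr\{(P-G)B\}$.

Then \eqref{e:key} holds, $\E Y=0$, and $\E Y^2\le\tr(GB^2)$. If $b,v>0$
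satisfy $\|B\|\le b$ and $\tr(GB^2)\le v$, then
\begin{align}
\E e^{tY}&\le e^{t^2v},&&|t|\le1/b,\label{e:mgf}\\
\E|Y|^m&\le c_m\,v\max(b,\sqrt v)^{m-2},&&m\ge2.\label{e:mom}
\end{align}
\end{lemma}

\begin{proof}
For a bounded operator $M$, the trace of the $k$th exterior power of
$M\Lambda$ is
$(k!)^{-1}\int_{W^k}\det(\langle z_{x_i},Mz_{x_j}\rangle)_{i,j}$. Summing
over $k$,
\[
\int\det(\langle z_{x_i},Mz_{x_j}\rangle)_{i,j}\dd\bx=\det(1+M\Lambda).
\]
Moreover,
\begin{equation}\label{e:ratio}
\frac{\det(\langle z_{x_i},(1+B)z_{x_j}\rangle)_{i,j}}
{\det(\langle z_{x_i},z_{x_j}\rangle)_{i,j}}=\det(1+PBP).
\end{equation}
Hence $\E\det(1+PBP)=\det(1+\Lambda+B\Lambda)/\det(1+\Lambda)=\det(1+BG)$,
which is \eqref{e:key}. Taking $B$ to be a scalar shows that $\#\bX$, and
hence $Y$, has all exponential moments.

Let $u_1,u_2,\ldots$ be an orthonormal basis for the range of $P$ which
diagonalizes $Pe^{tB}P$. By Jensen's inequality,
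\[
e^{t\tr(PB)}\le\prod_i\langle u_i,e^{tB}u_i\rangle
=\det\{1+P(e^{tB}-1)P\}.
\]
We take expectations, using \eqref{e:key}, and apply $1+y\le e^y$ to the
eigenvalues of $G^{1/2}(e^{tB}-1)G^{1/2}$. This gives
\[
\E e^{tY}\le\exp\tr\{G(e^{tB}-1-tB)\}.
\]
Expansion at $t=0$ yields $\E Y=0$ and $\E Y^2\le\tr(GB^2)$. Since
$e^y-1-y\le y^2$ for $|y|\le1$, we obtain \eqref{e:mgf}. For
$t=1/\max(b,\sqrt v)$, \eqref{e:mgf} gives $\E\cosh(tY)-1\le2t^2v$. As
$|y|^m$ is at most a constant times $\cosh y-1$, \eqref{e:mom} follows.
\end{proof}

(a) For $z_x=R^{1/2}\psi_x$ we have $\Lambda=GR$, $1+\Lambda=R$ and
$\Lambda(1+\Lambda)^{-1}=G$. By \eqref{e:density} and \eqref{e:gram},
Lemma~\ref{l:proj} applies.

\medskip
(b) Let $a$ be bounded and $|t|$ small. Replacing $\varphi$ by
$\varphi(1+ta)$ replaces $\psi_x$ by $D\psi_x$ and $G$ by $DGD$, where
$D=(1+ta)^{1/2}$. By \eqref{e:gram}, $L(x,y)$ becomes
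\[
\langle\psi_x,(D^{-2}-G)^{-1}\psi_y\rangle=\langle z_x,(1+B_t)z_y\rangle,
\qquad
1+B_t=\Bigl(1-R^{1/2}\frac{ta}{1+ta}R^{1/2}\Bigr)^{-1}.
\]
Thus $B_t$ is self-adjoint and $\|B_t-tA\|\le ct^2$, with $c$ depending
only on $\delta$ and $\sup|a|$. Since both densities integrate to one,
\eqref{e:ratio} and \eqref{e:key} give
\begin{equation}\label{e:LR}
\frac{f_{\varphi(1+ta)}}{f_\varphi}=\frac{\det(1+PB_tP)}{\det(1+GB_t)}.
\end{equation}
Differentiation at $t=0$ proves (b).

\medskip
(c) For bounded $a$ we have $\|A\|\le\sup|a|/\delta$. Since
$R\le1/\delta$ and $GR\le G/\delta$,
\[
\tr(GA^2)=\tr(GR\,aRa)\le\delta^{-2}\tr(aGa)
=\delta^{-2}w\int a^2\varphi\dd\mu .
\]
So Lemma~\ref{l:proj} gives the first two claims for bounded $a$.

For general $a$, write $a=\sum_{j\ge0}a_j$, where $a_0=a1\{|a|\le1\}$ and
$a_j=a1\{2^{j-1}<|a|\le2^j\}$ for $j\ge1$. By Section~\ref{s:lik},
$S(a)=\sum_jS(a_j)$ for each configuration. By the bounded case the
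partial sums are Cauchy in $L^2$, so the first two claims extend.

For the last claim, apply \eqref{e:mom} to $S(a_j)$ with $b=2^j/\delta$
and $v=cw2^{-j(q-2)}$. This gives
\[
\E|S(a_j)|^m\le c\bigl(w^{m/2}2^{-jm(q-2)/2}+w2^{-j(q-m)}\bigr).
\]
Minkowski's inequality completes the proof.

\medskip
(d) Put $\varphi_s=\{(1-s)\sqrt\varphi+s\sqrt{\varphi'}\}^2$ for
$0\le s\le1$. This is a $C^1$ path in $L^1(\mu)$ of functions admissible
with constant $\delta$. Its logarithmic derivative $a_s$ satisfies
$\int a_s^2\varphi_s\dd\mu=4\|\sqrt\varphi-\sqrt{\varphi'}\|^2_{L^2(\mu)}$.
Now integrate $\partial_sf_{\varphi_s}=f_{\varphi_s}S(a_s)$ over $s$ and
$\bx$, and use (c) and the Cauchy--Schwarz inequality.

\medskip
(e) Fix $s\in\R$, let $B=B_{st}$, and let $Z_s$ be the likelihood ratio
\eqref{e:LR} at $st$. The operator $PBP$ has at most $N$ non-zero
eigenvalues, each of size $O(t)$. The eigenvalues of $G^{1/2}BG^{1/2}$ are
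$O(t)$, and their absolute sum is $O(tw)$. Therefore
\[
\log Z_s=\tr\{(P-G)B\}-\tfrac12s^2t^2\{V-\tr(GAGA)\}+O\{t^3(N+w)\},
\]
where $V=\tr(PAPA)$. The remainder is $o_{\Prob}(1)$, since
$\E N\le w/\delta$. By Lemma~\ref{l:proj}, $\tr\{(P-G)(B-stA)\}$ has
second moment $O(t^4w)=o(1)$.

Adding a point replaces $P$ by $P+uu^*$ with a unit vector $u$ orthogonal
to the range of $P$. This increases $V$ by
\[
2\|PAu\|^2+\langle u,Au\rangle^2\le2\|A\|^2 .
\]
So \eqref{e:PP} gives $V-\E V=O_{\Prob}(\sqrt w)$. The non-random sequence
$\kappa=t^2\{\E V-\tr(GAGA)\}$ is bounded, and we have shown that
\begin{equation}\label{e:exp}
\log Z_s=stS(a)-s^2\kappa/2+o_{\Prob}(1).
\end{equation}

Using $\log(1+y)\le y$ in the numerator of \eqref{e:LR}, and
$\log(1+y)\ge y-y^2$ for small $y$ in the denominator, we get
$Z_s\le c\exp\tr\{(P-G)B\}$. By \eqref{e:mgf}, both $Z_s$ and $e^{stS(a)}$
are therefore bounded in $L^2$. Since $\E Z_s=1$, \eqref{e:exp} implies
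\[
\E e^{stS(a)}-e^{s^2\kappa/2}\to0\qquad\text{for every }s\in\R .
\]
Along any subsequence on which $\kappa\to\kappa_\infty$, it follows that
$tS(a)$ converges to $\mathcal N(0,\kappa_\infty)$ in law and with all
moments. Hence $\kappa-\tau^2\to0$, and (e) follows from \eqref{e:exp}
with $s=1$.

\section{A statistic which separates parameters}\label{a:test}

Fix a compact set $\Theta_1\subset O$ containing $\Theta$ in its interior.

\begin{lemma}\label{l:test}
There are statistics $T=T_n$, with values in a fixed space $\R^k$, and a
constant $c_0$ such that the following holds for large $n$. Adding a point
changes each coordinate of $T$ by at most $c_0$, and
\[
|\E_\theta T-\E_{\theta'}T|\ge w|\theta-\theta'|/c_0,\qquad
\theta,\theta'\in\Theta_1 .
\]
\end{lemma}

\begin{proof}
For a bounded Borel set $U\subset\R^d$, the probability that the
stationary DPP with kernel $C_\theta$ has no point in $U$ is
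\begin{equation}\label{e:void}
p_U(\theta)=\sum_{j\ge0}\frac{(-1)^j}{j!}\int_{U^j}
\det(C_\theta(x_i-x_l))_{i,l=1,\ldots,j}.
\end{equation}
By (C2) and Hadamard's inequality, this series and its termwise gradient
converge locally uniformly in $\theta$. Let $U$ be a ball centred at $0$
and $U'=U+x$ with $x\ne0$. As the radius tends to $0$, \eqref{e:void}
gives
\[
(p_Up_{U'}-p_{U\cup U'})/|U|^2\to|C_\theta(x)|^2,
\]
and the gradients converge too. By (C3), the functions $p_U$ therefore
separate the points of $O$, and their gradients span $\R^p$ at each point.

By compactness, finitely many of them form an immersion at all points of
$\Theta_1$. This map satisfies
\begin{equation}\label{e:bilip}
|\bm p(\theta)-\bm p(\theta')|\ge|\theta-\theta'|/c
\end{equation}
for all sufficiently close $\theta,\theta'\in\Theta_1$. The remaining
pairs lie in a compact set off the diagonal, and finitely many further
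functions separate them. So \eqref{e:bilip} holds on all of $\Theta_1$ for
some $\bm p=(p_{U_1},\ldots,p_{U_k})$.

In scheme (E), let $o=0$ and $\bm p^{(n)}=\bm p$. In scheme (S), carry the
sets $U_j$ to the sphere by the exponential map at a pole $o$, and let
$\bm p^{(n)}(\theta)$ be the vector of their void probabilities. By the
addition formula and Laplace's integral for Gegenbauer polynomials, the
kernel $C[g]$ at two points with geodesic distance $s$ equals
\[
\sum_{\ell\ge0}\frac{m_\ell}{\sigma_dr^d}\,g(\ell/r)
\int_{\mathbb S^{d-1}}\{\cos(s/r)+i\omega_1\sin(s/r)\}^\ell\dd\omega,
\]
where $\mathrm d\omega$ is the uniform probability measure. Here
$m_\ell/\sigma_d\sim\sigma_{d-1}\ell^{d-1}/(2\pi)^d$, and the inner
integral has modulus at most one. If $\ell/r\to y$, it tends to
$\int e^{iys\omega_1}\dd\omega$.

Take $g=\varphi_\theta$, or a partial derivative of $\varphi_\theta$ in
$\theta$. By (C1) and (C2), these Riemann sums converge to $C_\theta$ at
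distance $s$, or to its derivative, locally uniformly in $(\theta,s)$.
The series \eqref{e:void} then shows that $\bm p^{(n)}\to\bm p$ in $C^1$
on compact subsets of $O$. Thus $\bm p^{(n)}$ satisfies \eqref{e:bilip}
for large $n$, with a larger constant.

Choose $s_0$ such that all $U_j$ lie in the open ball of radius $s_0$
about $o$. Let $\gamma$ range over the translations in (E) and the
rotations in (S). Normalize Haar measure so that $\gamma o$ is distributed
according to volume, and put
\[
T_j(\bx)=\int1\{\bx\cap\gamma U_j=\emptyset\}\,
1\{\gamma o\in W_{\ominus s_0}\}\dd\gamma .
\]
Adding a point changes $T_j$ by at most the volume of $U_j$, and
$\E_\theta T=|W_{\ominus s_0}|\,\bm p^{(n)}(\theta)$. The lemma follows
from \eqref{e:window}.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{a:main}

Put $t=w^{-1/2}$ and $\varphi=\varphi_{\theta_0}$, and fix $m,m'$ with
$\max(p,2)<m<m'<q$. By Theorem~\ref{t:score}(c), $J$ is bounded, and
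\begin{equation}\label{e:Smom}
\E_\theta|tS_\theta|^{m'}\le c,\qquad\theta\in\Theta_1 .
\end{equation}

\emph{Pointwise expansion.} Fix $h\in\R^p$. Let $a=h\cdot a_{\theta_0}$
and $a^b=a1\{|a|\le b\}$. By (C2),
$\int(a-a^b)^2\varphi\dd\mu\le cb^{2-q}$. Hence \eqref{e:dqm} and
Theorem~\ref{t:score}(d) give
\[
\limsup_{n\to\infty}\E\Bigl|Z(h)-\frac{f_{\varphi(1+ta^b)}}{f_\varphi}\Bigr|
\le cb^{1-q/2}.
\]
Theorem~\ref{t:score}(c) gives
$\E|h\cdot\Delta-tS(a^b)|^2\le cb^{2-q}$. We apply
Theorem~\ref{t:score}(e) to $a^b$, and let first $n$ and then $b$ tend to
infinity. This yields
\begin{equation}\label{e:LAN}
Z(h)=\exp(h\cdot\Delta-\tfrac12h^\top Jh)+o_{\Prob}(1).
\end{equation}
Together with the Cram\'er--Wold device, it also shows that
$\Delta\to\mathcal N(0,J')$ in law along any subsequence on which
$J\to J'$.

\medskip
\emph{Tests.} Let $\mathcal E_s$ be the event
$|T-\E T|\le s\sqrt w/(2c_0)$, with $T$ from Lemma~\ref{l:test}. Suppose
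$\theta=\theta_0+th\in\Theta_1$ and $0\le s\le|h|$. Then $s\le c\sqrt w$
and $|\E_\theta T-\E T|\ge s\sqrt w/c_0$. By \eqref{e:PP}, applied to each
coordinate,
\begin{equation}\label{e:tests}
\Prob(\mathcal E_s^c)+\Prob_\theta(\mathcal E_s)\le ce^{-s^2/c}.
\end{equation}

(a) Suppose that $h^\top Jh\to0$ along a subsequence, for some unit vector
$h$. By \eqref{e:LAN}, $Z(sh)\to1$ in probability for each $s$. Since
$\E Z(sh)=1$, the convergence holds in $L^1$. So
$\Prob_{\theta_0+tsh}(\mathcal E_s)-\Prob(\mathcal E_s)\to0$, which
contradicts \eqref{e:tests} for large $s$. As $J$ is bounded, (a) follows
by compactness.

\medskip
(b) Let $Q$ be a unit cube of the integer grid which meets
$\sqrt w(\Theta-\theta_0)$, and let $s$ be its distance from $0$. For
large $n$, $\theta=\theta_0+th\in\Theta_1$ for all $h\in Q$. Since $m>p$,
Morrey's inequality for the $C^1$ function $Z^{1/m}$ gives
\begin{equation}\label{e:morrey}
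\|Z^{1/m}\|^m_{C^{0,1-p/m}(Q)}\le
c\int_QZ(h)\bigl(1+|tS_{\theta_0+th}|^m\bigr)\dd h .
\end{equation}
Multiplication by $Z(h)$ changes $\Prob$ into $\Prob_{\theta_0+th}$. Hence
H\"older's inequality, \eqref{e:Smom} and \eqref{e:tests} imply
\[
\E\Bigl(1_{\mathcal E_s}\sup_QZ\Bigr)\le
c\int_Q\Prob_{\theta_0+th}(\mathcal E_s)^{1-m/m'}\dd h\le ce^{-s^2/c}.
\]
With \eqref{e:tests} again, $\Prob(\sup_QZ\ge1)\le ce^{-s^2/c}$. Since
$Z(\hat h)\ge1$ for $\hat h=\sqrt w(\hat\theta-\theta_0)$, summation over
the cubes proves (b).

\medskip
(c) The limit law of $J^{-1/2}\Delta$ follows from (a) and the
subsequential limits found above. By \eqref{e:Smom} and \eqref{e:morrey},
the H\"older norm of $Z^{1/m}$ on any fixed cube is bounded in
probability. The same holds for
$\exp\{(h\cdot\Delta-\frac12h^\top Jh)/m\}$ and for its reciprocal. So
\eqref{e:LAN} holds uniformly on bounded sets, and we may take logarithms.

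\medskip
(d) Both $\hat h$ and $h^*=J^{-1}\Delta$ are bounded in probability, and
$\theta_0+th^*\in\Theta$ with probability tending to one. By (c),
\[
0\le\log Z(\hat h)-\log Z(h^*)
=-\tfrac12(\hat h-h^*)^\top J(\hat h-h^*)+o_{\Prob}(1).
\]
Thus $\hat h-h^*\to0$ in probability, and
$2\log Z(\hat h)=\Delta^\top J^{-1}\Delta+o_{\Prob}(1)$. This gives the
two limit laws, and (b) gives the convergence of moments.

\medskip
(e) By Theorem~\ref{t:score}(c) and polarization, it suffices to show for
bounded $a$ that $\Var S(a)/w$ has a limit not depending on $W_0$. Let
$\bX$ now be the stationary process on $\R^d$. For a bounded Borel set
$U$, let $S_U$ be the score in direction $a$ computed from $\bX\cap U$,
and let $N_U=\#(\bX\cap U)$. Put $b=\sup|a|/\delta$.

By Theorem~\ref{t:score}(b), the functions $bN_U\pm S_U$ are increasing.
Let $U$ and $U'$ be disjoint. We apply negative association once with both
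plus signs and once with both minus signs, and add. As in \cite{PDL}, this
gives
\[
\Cov(S_U,S_{U'})\le-b^2\Cov(N_U,N_{U'})
=b^2\int_U\int_{U'}|C_{\theta_0}(x-y)|^2\dd x\dd y .
\]
If instead $U'\subset U$, then $\Cov(S_U,S_{U'})=\Var S_{U'}$. Indeed,
both sides are the derivative at $u=0$ of the mean of the statistic
$S_{U'}$ under $\varphi(1+ua)$. Differentiation under the expectation is
allowed, because the $u$-derivative of the ratio \eqref{e:LR} is at most
$c^{N_U+1}$ for small $u$.

For a finite partition $U=\bigcup_iU_i$, expanding
$\Var(S_U-\sum_iS_{U_i})\ge0$ now shows that
\[
F(U)=\Var S_U-b^2\int_U\int_{U^c}|C_{\theta_0}(x-y)|^2\dd x\dd y
\]
satisfies $F(U)\ge\sum_iF(U_i)$. Also, $F$ is translation invariant and
$|F(U)|\le c|U|$.

Let $\iota$ be the supremum of $F(Q)/|Q|$ over half-open cubes $Q$. Let
$U_0$ be bounded with a boundary of volume zero. Filling $rU_0$ with
translates of a fixed cube, up to a set of volume $o(r^d)$, gives
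\[
\liminf_{r\to\infty}F(rU_0)/r^d\ge\iota|U_0| .
\]
Apply this to $W_0$ and to $Q_0\setminus W_0$, where $Q_0\supset W_0$ is a
cube. Since $F(rQ_0)\le\iota r^d|Q_0|$, superadditivity forces
$F(rW_0)/r^d\to\iota|W_0|$. Finally, $C_{\theta_0}\in L^2(\R^d)$ and
\begin{equation}\label{e:edge}
\int_W\int_{W^c}|C_{\theta_0}(x-y)|^2\dd x\dd y\le
|W\setminus W_{\ominus s}|\int|C_{\theta_0}|^2
+w\int_{|x|\ge s}|C_{\theta_0}|^2
\end{equation}
for every $s$. So the left side is $o(w)$ by \eqref{e:window}, and
$\Var S_W/w\to\iota$. Parts (a) and (d) complete the proof.

\section{Proof of Theorem~\ref{t:approx}}\label{a:approx}

In this appendix $o(w)$ denotes non-random quantities which are uniform in
$\theta\in\Theta_1$. Define
\[
g_\theta(\bx)=\det(C[\chi_\theta](x_i,x_j))_{i,j}\big/\det(1+K[\chi_\theta]).
\]
This is the density of the DPP with operator
$K[\chi_\theta](1+K[\chi_\theta])^{-1}$, whose mean number of points is at
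most $cw$. We first show that
\begin{equation}\label{e:compare}
\tilde f_\theta=e^{o(w)}g_\theta,\qquad f_\theta\le e^{o(w)}g_\theta .
\end{equation}

We use an argument of Laptev and Safarov \cite{LS}. Let $M$ be the Fourier
multiplier on $L^2(\R^d)$ with a bounded integrable symbol $g\ge0$. Let
$u\in L^2(W)$ be a unit eigenvector of $K[g]$ with eigenvalue $\lambda$.
The spectral measure of $M$ in $u$ has mean $\lambda$ and variance
$\|1_{W^c}Mu\|^2$. For $F\in C^2[0,\sup g]$ with $F(0)=0$, Taylor's
formula and summation over an eigenbasis give
\[
\Bigl|\tr F(K[g])-w\int F(g)\dd\mu\Bigr|\le
\tfrac12\sup|F''|\int_W\int_{W^c}|C[g](x,y)|^2\dd x\dd y .
\]
The functions $\varphi_\theta$ and $\chi_\theta$, $\theta\in\Theta_1$,
form a compact subset of $L^2(\mu)$. For these functions the right side is
therefore $o(w)$, by the estimate \eqref{e:edge}. Since
$1+\chi_\theta=1/(1-\varphi_\theta)$, both $\log\det(1-K[\varphi_\theta])$
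and $-\log\det(1+K[\chi_\theta])$ equal
$w\int\log(1-\varphi_\theta)\dd\mu+o(w)$.

This proves the first relation in \eqref{e:compare}. For the second,
Plancherel's theorem gives $G\le\varphi_\theta$ as operators on $H$. So
$R\le(1-\varphi_\theta)^{-1}$, and by \eqref{e:gram},
$\det(L(x_i,x_j))\le\det(C[\chi_\theta](x_i,x_j))$.

Next, Lemma~\ref{l:proj} applies to $g_\theta$ with
$z_x(\xi)=\sqrt{\chi_\theta(\xi)}e^{-i\xi\cdot x}$. With the corresponding
$P$ and $G$, the derivative of $\log g_\theta$ when $\chi_\theta$ moves in
the direction $a\chi_\theta$, $a$ bounded, is $\tr\{(P-G)a\}$. Moreover
$\tr(Ga^2)\le w\int a^2\chi_\theta\dd\mu$ and
$\nabla_\theta\log\chi_\theta=a_\theta/(1-\varphi_\theta)$. Hence the
proof of Theorem~\ref{t:score}(c) gives, with $m,m'$ as in
Appendix~\ref{a:main},
\begin{equation}\label{e:gmom}
\int|\nabla_\theta\log g_\theta|^{m'}g_\theta\dd\bx\le cw^{m'/2},
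\qquad\theta\in\Theta_1 .
\end{equation}

Let $T$ be as in Lemma~\ref{l:test}, and fix $\varepsilon'>0$. By
\eqref{e:PP}, $T$ lies within $\varepsilon'w$ of its $g_\theta$-mean
outside an event of $g_\theta$-probability at most $ce^{-w/c}$. By
\eqref{e:compare}, the $f_\theta$-probability of that event also tends to
zero, uniformly in $\theta$. Since $T$ concentrates under $f_\theta$ as
well, its means under $f_\theta$ and $g_\theta$ differ by $o(w)$.
Consequently, for large $n$, the event
$\mathcal E=\{|T-\E T|\le\varepsilon w/(4c_0)\}$ satisfies
\[
\Prob(\mathcal E^c)\le e^{-w/c},\qquad
\int_{\mathcal E}g_\theta\dd\bx\le e^{-w/c}\quad
\text{if }\theta\in\Theta_1,\ |\theta-\theta_0|\ge\varepsilon/2 .
\]

Cover $\Theta_\varepsilon=\{\theta\in\Theta:|\theta-\theta_0|\ge\varepsilon\}$
by finitely many fixed cubes contained in
$\{\theta\in\Theta_1:|\theta-\theta_0|\ge\varepsilon/2\}$. Morrey's
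inequality for $g_\theta^{1/m}$ on each cube, H\"older's inequality and
\eqref{e:gmom} give
\[
\int_{\mathcal E}\sup_{\theta\in\Theta_\varepsilon}g_\theta\dd\bx
\le cw^{m/2}e^{-w/c}.
\]
If $\tilde\theta\in\Theta_\varepsilon$, then
$\tilde f_{\tilde\theta}\ge\tilde f_{\theta_0}$, and \eqref{e:compare}
yields
$f_{\theta_0}\le e^{o(w)}\sup_{\theta\in\Theta_\varepsilon}g_\theta$.
Therefore
\[
\Prob(\tilde\theta\in\Theta_\varepsilon)\le
\Prob(\mathcal E^c)+e^{o(w)}\int_{\mathcal E}
\sup_{\theta\in\Theta_\varepsilon}g_\theta\dd\bx\le e^{-w/c}
\]
for large $n$, which proves the theorem.

\begin{thebibliography}{99}\small

\bibitem{BL} C.~A.~N. Biscio and F.~Lavancier. Contrast estimation for
parametric stationary determinantal point processes. \emph{Scand. J.
Stat.}, 44:204--229, 2017.

\bibitem{BMRU} V.-E. Brunel, A.~Moitra, P.~Rigollet, and J.~Urschel. Rates
of estimation for determinantal point processes. In \emph{Proceedings of
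the Conference on Learning Theory}, 2017.

\bibitem{DL} D.~Dereudre and F.~Lavancier. Consistency of likelihood
estimation for Gibbs point processes. \emph{Ann. Statist.}, 45:744--770,
2017.

\bibitem{DKM} M.~Derezi\'nski, R.~Khanna, and M.~W. Mahoney. Improved
guarantees and a multiple-descent curve for column subset selection and
the Nystr\"om method. In \emph{Advances in Neural Information Processing
Systems 33}, 2020.

\bibitem{Ghosh} S.~Ghosh. Determinantal processes and completeness of
random exponentials: the critical case. \emph{Probab. Theory Related
Fields}, 163:643--665, 2015.

\bibitem{IH} I.~A. Ibragimov and R.~Z. Has'minskii. \emph{Statistical
Estimation: Asymptotic Theory}. Springer, New York, 1981.

\bibitem{Jensen} J.~L. Jensen. Asymptotic normality of estimates in
spatial point processes. \emph{Scand. J. Stat.}, 20:97--109, 1993.

\bibitem{KL} A.~Kassel and T.~L\'evy. On the mean projection theorem for
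determinantal point processes. \emph{ALEA Lat. Am. J. Probab. Math.
Stat.}, 20, 2023.

\bibitem{LS} A.~Laptev and Yu.~Safarov. Szeg\"o type limit theorems.
\emph{J. Funct. Anal.}, 138:544--559, 1996.

\bibitem{LMR} F.~Lavancier, J.~M{\o}ller, and E.~Rubak. Determinantal
point process models and statistical inference. \emph{J. R. Stat. Soc.
Ser. B}, 77:853--877, 2015.

\bibitem{LPW} F.~Lavancier, A.~Poinas, and R.~Waagepetersen. Adaptive
estimating function inference for nonstationary determinantal point
processes. \emph{Scand. J. Stat.}, 48:87--107, 2021.

\bibitem{LCY} L.~Le~Cam and G.~L. Yang. \emph{Asymptotics in Statistics:
Some Basic Concepts}. Second edition, Springer, New York, 2000.

\bibitem{Lyons} R.~Lyons. Determinantal probability: basic properties and
conjectures. In \emph{Proceedings of the International Congress of
Mathematicians, Seoul}, volume IV, pages 137--161, 2014.

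\bibitem{Macchi} O.~Macchi. The coincidence approach to stochastic point
processes. \emph{Adv. Appl. Probab.}, 7:83--122, 1975.

\bibitem{MNPR} J.~M{\o}ller, M.~Nielsen, E.~Porcu, and E.~Rubak.
Determinantal point process models on the sphere. \emph{Bernoulli},
24:1171--1201, 2018. Numbering refers to arXiv:1607.03675.

\bibitem{PP} R.~Pemantle and Y.~Peres. Concentration of Lipschitz
functionals of determinantal and other strong Rayleigh measures.
\emph{Combin. Probab. Comput.}, 23:140--160, 2014.

\bibitem{PDL} A.~Poinas, B.~Delyon, and F.~Lavancier. Mixing properties
and central limit theorem for associated point processes.
\emph{Bernoulli}, 25:1724--1754, 2019.

\bibitem{PL} A.~Poinas and F.~Lavancier. Asymptotic approximation of the
likelihood of stationary determinantal point processes. \emph{Scand. J.
Stat.}, 50:842--874, 2023.

\end{thebibliography}
\end{document}
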